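\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\bT}{\mathbb T}
\newcommand{\kk}{\Bbbk}
\newcommand{\hq}{\hat q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\tA}{\widetilde A}
\newcommand{\tU}{\widetilde U}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\Ucl}{U^{\mathrm{cl}}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\sa}{\mathsf a}
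\newcommand{\sbb}{\mathsf b}
\newcommand{\scc}{\mathsf c}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}

\title[Representations of quantum cluster varieties]{Irreducible representations of quantum cluster varieties: all roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the irreducible representations of locally acyclic quantum cluster algebras and quantum cluster Poisson algebras at an arbitrary root of unity. Over each point of the center they are indexed by chambers of a periodic hyperplane arrangement, and their dimensions are obtained by counting lattice points. This determines the Azumaya locus. The results apply to quantum higher Teichm\"uller theory for $\SL(n)$ on unpunctured surfaces with at least two marked points, and to reduced stated $\SL(n)$-skein algebras of polygons. For framed local systems, the dimensions are proportional to the coefficients of a power of the Steinberg character.
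\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
A triangulated surface determines quantum tori of types $A$ and $X$. Mutations glue them into the quantum cluster varieties of higher Teichm\"uller theory \cite{FG06,FG09,GS}. The quantum traces of L\^e and Yu \cite{LY} map reduced stated $\SL(n)$-skein algebras to these tori, and for a polygon the image of the $A$-trace is the quantum cluster algebra \cite{HW,CHW}.

At a root of unity such algebras are typically finite over their centers. By the Unicity theorem \cite{BG,FKBL}, a generic point of the center then carries one irreducible representation, whose dimension is the PI-degree. Karuo and Wang computed the centers and PI-degrees of the $A$-tori at odd roots of unity \cite{KW24} and, under some parity restrictions, at even roots \cite{KW25}. They name the irreducible representations of the quantum cluster algebras of $\mathfrak{sl}_n$ as a goal \cite[Section 1.3]{KW25}. A quantum torus sees only the generic representations. It does not tell which points are Azumaya, or what lies over the other points.

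The same problem arises for every root of unity quantum cluster algebra \cite{NTY,HLY}. Muller, Nguyen, Trampel and Yakimov call the classification of irreducible representations a fundamental open problem \cite[Section 1.3]{MNTY}. They treat the representations of maximal dimension, for algebras of type $A$ over $\bC$ and roots of odd order coprime to the symmetrizers. Assuming finite generation and equality with the upper cluster algebra, they show that smooth points off the frozen divisors are Azumaya. For results on particular families see \cite{KK,BFR}.

Two new phenomena appear outside that setting. At even or non-coprime roots, smaller representations occur even when the classical variety is smooth. In type $X$ the classical variety is usually singular, and representations of several dimensions lie over one point. We give a classification that covers both.

\subsection{Main results}
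Let $\kk$ be an algebraically closed field of any characteristic, and let $\hq\in\kk$ be any root of unity. Consider a quantum seed with lattice $\bZ^I$, skew form $\omega$, exchange vectors $b_i$, symmetrizers $d_i$ and exchange matrix $B$. Let $N_i$ be the order of $\hq^{2d_i}$. Let $\tU$ be the quantum upper cluster algebra, with the frozen variables inverted.

Fix a subgroup $\Lambda\subset\bZ^I$ containing all $b_i$. Let $U\subset\tU$ consist of the Laurent polynomials with exponents in $\Lambda$. The choice $\Lambda=\bZ^I$ gives type $A$, and $\Lambda=\sum\bZ b_i$ gives type $X$. We assume one of the following conditions.
\begin{enumerate}
\item[(H1)] $B$ is Banff or sink-recurrent, or more generally lies in the class $\cC$ of Definition~\ref{def:C}.
\item[(H2)] All $N_i$ are equal, and the classical cluster algebra over $\kk$ is locally acyclic.
\item[(H3)] $\kk=\bC$, and the seed is the $\SL(n)$ seed of a connected triangulable surface with no interior punctures and at least two marked points.
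\end{enumerate}
The first part of (H2) is automatic for connected skew-symmetric quivers. Condition (H1) holds for acyclic seeds, open positroid varieties and braid varieties \cite{Mul13,MS,GLSS,GLS}.

For a subgroup $\Lambda'\subset\bZ^I$, write $\Rad\Lambda'$ for the radical of $\hq^{2\omega}$ on $\Lambda'$, and put $\deg\Lambda'=[\Lambda':\Rad\Lambda']^{1/2}$. This is the PI-degree of the quantum torus of $\Lambda'$. For a set $S$ of mutable vertices, let $f\colon\bZ^I\to\bZ^S$ be the projection, and set
\begin{equation}\label{eq:lattices}
\begin{gathered}
\Lambda_S=\Lambda\cap\ker f,\qquad
\Lambda^c=\{m\in\Lambda\mid \hq^{2\omega(m,v)}=1\text{ for all }v\in\Lambda_S\},\\
M=f(\Lambda),\qquad K=f(\Lambda^c),\qquad K_0=f(\Rad\Lambda).
\end{gathered}
\end{equation}
Given $c\in\bZ^S$, a \textbf{chamber} is a nonempty set of the form
\begin{equation}\label{eq:chamber}
\Delta_z=\{p\in c+M\mid N_iz_i\le p_i<N_i(z_i+1)\text{ for all }i\in S\},\qquad z\in\bZ^S.
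\end{equation}

\begin{introthm}[Theorem~\ref{thm:main}]\label{thm:1}
Assume (H1), (H2) or (H3). Then $U$ is finite over its center, the center is finitely generated, and the PI-degree is $D=\deg\Lambda$. For every maximal ideal $\fm$ of the center there are a seed, a set $S$ of pairwise non-adjacent mutable vertices of that seed, and $c\in\bZ^S$, with the following properties.
\begin{enumerate}
\item The irreducible representations over $\fm$ are in bijection with the chambers modulo translation by $K$.
\item The representation attached to $\Delta$ has dimension $|\Delta|\cdot\deg\Lambda_S$.
\item The point $\fm$ is Azumaya if and only if $K=K_0$ and there is only one chamber modulo $K$.
\end{enumerate}
\end{introthm}

The set $S$ records the cluster variables that vanish at $\fm$. The representations are constructed explicitly. In type $A$ the answer simplifies.

\begin{introthm}[Theorem~\ref{thm:A}]\label{thm:2}
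In Theorem~\ref{thm:1}, let $\Lambda=\bZ^I$. There are exactly $[\bigoplus_{i\in S}N_i\bZ:K]$ irreducible representations over $\fm$, and each has dimension
$$\deg(\bZ^{I\setminus S})\prod_{i\in S}N_i .$$
In characteristic zero, the Azumaya locus equals the smooth locus of the center.
\end{introthm}

Under (H3) this classifies the irreducible representations of the quantum upper cluster algebras of $\mathfrak{sl}_n$, for all $n$ and all roots of unity. For polygons these are the reduced stated skein algebras (Corollary~\ref{cor:skein}). The PI-degrees of the reduced $A$-tori studied in \cite{KW24,KW25} are the case $S=\emptyset$.

For the moduli space of framed local systems, the arrangement has a geometric meaning. Assume (H3), and let $\Lambda$ be the lattice of monomials that do not depend on the decorations. All $N_i$ equal the order $N$ of $q^2$, where $q=\hq^{2n^2}$. A Frobenius map assigns to $\fm$ a framed local system $\xi$, called a shadow of $\fm$. Suppose that $\xi$ is a sum of $r$ indecomposable framed local systems, of ranks $n_1,\dots,n_r$. Let $\tau$ be the number of triangles in a triangulation, and put
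\begin{equation}\label{eq:St}
e_{ab}=\frac{\tau n_an_b}{2},\qquad e=\sum_{a<b}e_{ab},\qquad
\mathrm{St}_\xi=\prod_{1\le a<b\le r}\Bigl(\sum_{j=0}^{N-1}(t_a/t_b)^j\Bigr)^{e_{ab}} .
\end{equation}
The exponents of $\mathrm{St}_\xi$ lie in $Q=\{\lambda\in\bZ^r\mid\sum\lambda_a=0\}$. Write $\mathrm{mult}(\lambda)$ for its coefficients.

\begin{introthm}[Theorem~\ref{thm:St}]\label{thm:3}
There are a coset $\Xi\in Q/NQ$ and positive integers $\mu,\nu$ such that the irreducible representations over $\fm$ map $\nu$-to-one onto $\{\lambda\in\Xi\mid\mathrm{mult}(\lambda)\neq0\}$. Those attached to $\lambda$ have dimension
$$\frac{D}{\mu\nu N^{e-r+1}}\,\mathrm{mult}(\lambda).$$
If the surface is a polygon, or if the order of $\hq^2$ is coprime to $2n$, then $\mu=\nu=1$.
\end{introthm}

For a $2s$-gon whose flags alternate between two opposite flags, the dimensions are exactly weight multiplicities of the $(s-1)$-st tensor power of the Steinberg module (Example~\ref{ex:St}).

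Several ideas in the proofs come from earlier work. The reduction to isolated seeds is Muller's \cite{Mul13,Mul14}, and we carry it out over the center of the quantum algebra. The description of simple modules by chambers goes back to Musson and Van den Bergh \cite{MV}. Its periodic version for hypertoric algebras in positive characteristic is due to McBreen and Webster \cite{MW}; see \cite{Gan,Coo} for multiplicative hypertoric algebras at roots of unity. Our Frobenius map extends those of \cite{FG09,NTY} beyond odd orders. Hu and Shende \cite{HS} prove a property of Fock--Goncharov quivers related to Proposition~\ref{prop:cover}, called sub-peelability, also by cutting the surface.

\subsection{Further directions}
Theorem~\ref{thm:main} holds for an arbitrary seed at every point that is isolated in the sense of Definition~\ref{def:chart}. The conditions (H1)--(H3) only ensure that all points are isolated. We do not treat non-isolated points, which we expect for surfaces with interior punctures when $n\geq3$. We also do not treat representations on which a frozen variable acts as zero.

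\section{Preliminaries}
This section fixes our conventions for quantum tori and quantum cluster algebras, and introduces the class $\cC$.

\subsection{Notations}
Let $\ell$ be the order of $\hq^2$. It is invertible in $\kk$. We write $\ep_j$ for the standard basis of $\bZ^I$ and $m_j$ for the coordinates of $m\in\bZ^I$. The operation $[a]_+=\max(a,0)$ is applied to vectors coordinatewise.

\subsection{Quantum tori}
Let $\omega$ be an integral skew form on $\bZ^I$. For a subgroup $\Lambda'$, the \textbf{quantum torus} $\bT(\Lambda')$ has basis $x^m$ $(m\in\Lambda')$ and product
$$x^mx^{m'}=\hq^{\omega(m,m')}x^{m+m'}.$$
Its center is $\bT(\Rad\Lambda')$, and $\ell\Lambda'\subset\Rad\Lambda'$. Every character of the center carries exactly one simple module, of dimension $\deg\Lambda'$ \cite[Section 7]{DP}.

\subsection{Quantum cluster algebras}
We follow \cite{BZ}. A \textbf{quantum seed} consists of the form $\omega$, a subset of mutable vertices in $I$, and vectors $b_i=(b_{ji})_{j\in I}$ indexed by the mutable vertices, such that
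\begin{equation}\label{eq:compat}
\omega(b_i,m)=d_im_i\qquad(m\in\bZ^I)
\end{equation}
for some positive integers $d_i$. The $b_i$ are then linearly independent, and the mutable part $B$ of $(b_{ji})$ is skew-symmetrizable. We draw an arrow $j\to i$ when $b_{ji}>0$.

Put $x_j=x^{\ep_j}$, $y_i=x^{b_i}$ and $q_i=\hq^{d_i}$. Then $y_ix^m=q_i^{2m_i}x^my_i$, and $q_i^2$ has order $N_i$. The element
\begin{equation}\label{eq:h}
h_i=\prod_{j=1}^{N_i}(1+q_i^{2j-1}y_i)=1+q_i^{N_i^2}y_i^{N_i}
\end{equation}
is central, and $q_i^{N_i^2}=\pm1$.

The mutation $\mu_i$ replaces $x_i$ by $x_i'=x^{g_i}+x^{g_i+b_i}$, where $g_i=-\ep_i+[-b_i]_+$. For $a\geq0$ we have
\begin{equation}\label{eq:mut}
(x_i')^a=\prod_{j=1}^{a}(1+q_i^{2j-1}y_i)\cdot x^{ag_i}.
\end{equation}
Iterated mutations give seeds $t$ with the same $d_i$. Their quantum tori $\bT_t$ have a common skew field of fractions $\mathcal F$. Set $\tU=\bigcap_t\bT_t$. Let $\tA$ be generated by all cluster variables and the inverses of the frozen ones. The Laurent expansions of \cite{BZ} have coefficients in $\bZ[\hq^{\pm1}]$ and specialize to $\kk$. Hence $\tA\subset\tU$; see also \cite[Theorem 3.10]{NTY}. The $\ell$-th power of every cluster variable is central.

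Since $\Lambda$ contains the $b_i$, all exchange relations are homogeneous for the grading by $\bZ^I/\Lambda$. Thus $\tU$ is graded, and $U$ is its part of degree zero. When we work in another seed, $\Lambda$ denotes the lattice of degree zero monomials in that seed. We write $\tZ$ and $Z$ for the centers of $\tU$ and $U$, and put $Z_0=\tZ\cap U\subset Z$.

The same construction with $\hq=1$ gives the classical upper cluster algebra. We denote it by $\Ucl$, its cluster variables by $X$, and its spectrum by $Y$.

\subsection{A class of exchange matrices}
A set $S$ of mutable vertices is \textbf{isolated} if no arrow joins two of its vertices. It is \textbf{recurrent} if every vertex of $S$ with a neighbor in $S$ has both an incoming and an outgoing arrow within $S$.

\begin{dfn}\label{def:C}
Let $\cC$ be the smallest mutation invariant class of skew-symmetrizable matrices that contains the zero matrices and has the following property. If every recurrent subset for $B$ lies in a proper subset $J$ with $B|_J\in\cC$, then $B\in\cC$.
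\end{dfn}

By induction, $\cC$ is closed under direct sums. If an arrow lies on no bi-infinite path, a recurrent subset misses one of its ends. Hence $\cC$ contains the acyclic and the Banff quivers \cite{Mul13,MS}. A recurrent subset misses either a given sink or all the neighbors of that sink. Hence $\cC$ contains the sink-recurrent quivers of \cite[Definition 5.4]{GLSS}.

\section{Local structure over the center}
We attach to a point of the center a set of vanishing cluster variables in each seed. When this set is isolated, $U$ has an explicit form near the point.

\subsection{Vanishing sets}
Let $\fm$ be a maximal ideal of $Z$, and put $\fn=\fm\cap Z_0$. The subscript $\fn$ denotes localization at $Z_0\setminus\fn$. The degree zero part of $\tZ_\fn$ is local. Therefore the homogeneous non-units of $\tZ_\fn$ span a proper graded ideal $\fM$.

A cluster variable $x$ \textbf{vanishes at $\fm$} if $x^\ell\in\fM$. For $\Lambda=\bZ^I$ this simply means $x^\ell\in\fm$. Let $S(t,\fm)$ be the set of vertices of the seed $t$ whose variables vanish at $\fm$.

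\begin{lem}\label{lem:rec}
Let $V\neq0$ be an $\tA$-module on which each cluster variable acts nilpotently or bijectively. In every seed, the set $S$ of vertices whose variables act nilpotently is recurrent. In particular, $S(t,\fm)$ is recurrent.
\end{lem}

\begin{proof}
Suppose that $i\in S$ has a neighbor $j\in S$, and that all arrows between $i$ and $S$ have the same direction. Then $x_i'x_i=R_1+R_2$, where the monomial $R_1$ contains $x_j$, and the monomial $R_2$ contains no variable from $S$. The operators $x_i$ and $x_j$ are nilpotent and commute up to a scalar, so they kill a common vector $v\ne0$. Then $R_2v=0$, a contradiction.

For the last claim take $V=\tU_\fn/\fM\tU_\fn$. We must check that $V\neq0$. The dimension of $\mathcal F$ over its center divides a power of $\ell$, so we can normalize the trace of left multiplication to send $1$ to $1$. In any seed, this trace fixes the central monomials and kills the others. It is therefore a $\tZ$-linear projection of $\tU$ onto $\tZ$. It maps $\fM\tU_\fn$ into $\fM$, so $1\notin\fM\tU_\fn$.
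\end{proof}

\begin{dfn}\label{def:chart}
The point $\fm$ is \textbf{isolated} if $S(t,\fm)$ is isolated for some seed $t$. A \textbf{chart} at $\fm$ is a seed $t$ such that $S=S(t,\fm)$ is isolated and $x_i'$ vanishes at $\fm$ for every $i\in S$.
\end{dfn}

Every isolated point has a chart. Indeed, if $x_i'$ does not vanish, then mutation at $i$ replaces $S$ by the isolated set $S\setminus\{i\}$.

\begin{prop}\label{prop:C}
Suppose that $S(t,\fm)\subset J$, and that the restriction to $J$ of the exchange matrix of $t$ lies in $\cC$. Then $\fm$ is isolated. In particular, all points are isolated under (H1).
\end{prop}

\begin{proof}
We use induction on the construction of $\cC$. The case of a zero matrix is clear. Mutations in $J$ keep the variables outside $J$, so they preserve the inclusion of the vanishing set in $J$. In the remaining case, Lemma~\ref{lem:rec} puts the vanishing set in a proper subset of $J$, to which the induction hypothesis applies.
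\end{proof}

\subsection{The Frobenius map and shadows}\label{sec:Frob}
In this subsection all $N_i$ are equal to $N$. The lattice
$$\Lambda_0=\{m\in\bZ^I\mid Nm\in\Rad\bZ^I\}$$
contains $\ell\bZ^I$ and all $b_i$. Let $\Ucl_0=\Ucl\cap\kk[\Lambda_0]$. This is the degree zero part of a grading by a finite group, so $\Ucl$ is integral over $\Ucl_0$.

\begin{lem}\label{lem:Frob}
There is an embedding $\varphi\colon\Ucl_0\to\tZ$ which multiplies degrees by $N$ and satisfies $\varphi(X^\ell)\in\kk^\times x^{N\ell}$ for every pair of corresponding cluster variables $X,x$. The ring $\tZ$ is integral over the image of $\varphi$.
\end{lem}

\begin{proof}
Put $s_i=q_i^{N^2}=\pm1$. The torus $\bT(N\Lambda_0)$ is commutative, the $b_i$ are independent, and $\kk^\times$ is divisible. So there is an isomorphism $\varphi\colon\kk[\Lambda_0]\to\bT(N\Lambda_0)$ with
\begin{equation}\label{eq:phi}
\varphi(X^m)\in\kk^\times x^{Nm}\quad(m\in\Lambda_0),\qquad \varphi(X^{b_i})=s_ix^{Nb_i}.
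\end{equation}
Extend $\varphi$ to the fields of fractions. We claim that \eqref{eq:phi} holds in every seed.

Assume it for $t$, and let $t'=\mu_it$. Let $m\mapsto\bar m$ be the linear map that sends $\ep_i$ to $g_i$ and fixes the other $\ep_j$. It identifies the forms of $t'$ and $t$. By \eqref{eq:mut},
$$X_{t'}^m=(1+X_t^{b_i})^{m_i}X_t^{\bar m},\qquad x_{t'}^{Nm}=h_i^{m_i}x_t^{N\bar m}.$$
Since $\varphi(1+X_t^{b_i})=h_i$, the first half of \eqref{eq:phi} holds for $t'$.

The new exchange vectors satisfy $\bar b_i'=-b_i$, and $\bar b_j'=b_j+ab_i$ with $a\in\{0,|b_{ij}|\}$ for $j\neq i$. The second half of \eqref{eq:phi} for $b_i'$ follows from $s_i^{-1}=s_i$. For $j\neq i$ it follows from
$$\varphi(X^{b_j+ab_i})=s_js_i^a\,x^{Nb_j}x^{Nab_i}=s_js_i^{a+a^2}x^{N(b_j+ab_i)}=s_jx^{N(b_j+ab_i)}.$$
This proves the claim. Hence $\varphi(\Ucl_0)=\bigcap_t\bT_t(N\Lambda_0)\subset\tZ$.

The center of each $\bT_t$ is finite over the normal ring $\bT_t(N\Lambda_0)$. These rings have a common field of fractions. The minimal polynomial of an element of $\tZ$ over that field therefore has its coefficients in their intersection.
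\end{proof}

Choose a maximal ideal of $\tZ_\fn$ containing $\fM$, pull it back by $\varphi$, and lift the resulting prime to a point $\xi\in Y$. We call $\xi$ a \textbf{shadow} of $\fm$. Homogeneous elements outside $\fM$ are units, so
\begin{equation}\label{eq:shadow}
x\text{ vanishes at }\fm\iff X\text{ vanishes at }\xi .
\end{equation}

\begin{cor}\label{cor:H2}
Suppose that every point of $Y$ admits a seed and a set $J$ of mutable vertices such that $B|_J\in\cC$ and no variable outside $J$ vanishes at the point. Then every $\fm$ is isolated. In particular, this holds under (H2).
\end{cor}

\begin{proof}
Apply \eqref{eq:shadow} and Proposition~\ref{prop:C}. A cover by acyclic cluster localizations \cite{Mul13} provides such sets $J$, with $B|_J$ acyclic.
\end{proof}

\subsection{The local model}
Fix a seed and an isolated set $S$, and put $\bT=\bT(\bZ^I)$. For $m\in\bZ^I$ define
$$u_m=\prod_{i\in S}\prod_{j=1}^{[-m_i]_+}(1+q_i^{2j-1}y_i)\cdot x^m .$$
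Since $S$ is isolated, $b_i\in\Lambda_S$ for $i\in S$. By \eqref{eq:compat}, these $y_i$ commute with $\bT(\ker f)$, and hence with each other. The element $u_m$ is homogeneous of degree $f(m)$ for the $\bZ^S$-grading of $\bT$. If $f(m)$ and $f(m')$ lie in a common closed orthant, then
\begin{equation}\label{eq:orth}
u_mu_{m'}\in\kk^\times u_{m+m'} .
\end{equation}
Let $\tU_S$ be the span of all $u_m$, and let $U_S$ be the span of those with $m\in\Lambda$. Put $L=\Rad\Lambda$.

\begin{lem}\label{lem:model}
Let $\pi=\prod_{j\notin S}x_j^\ell$.
\begin{enumerate}
\item $\tA[\pi^{-1}]=\tU[\pi^{-1}]=\tU_S$.
\item The center of $U_S$ is spanned by the $u_m$ with $m\in L$. It is finitely generated, and $U_S$ is a finite module over it.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{eq:mut} and \eqref{eq:orth}, each $u_m$ is a product of nonnegative powers of $x_i,x_i'$ $(i\in S)$ and a Laurent monomial in the other variables. So $\tU_S\subset\tA[\pi^{-1}]$.

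Conversely, let $w\in\tU$ and $i\in S$. Then $w$ is a Laurent polynomial in the seed mutated at $i$. By \eqref{eq:mut}, for $a>0$ its part of degree $-a$ in $x_i$ is left divisible by $\prod_{j=1}^a(1+q_i^{2j-1}y_i)$. These conditions are homogeneous for the $\bZ^S$-grading. The torus $\bT$ is free over the Laurent polynomial ring in the $y_i$ $(i\in S)$, and the polynomials for different $i$ are coprime. Hence $w\in\tU_S$. Finally, $\tU_S$ is stable under multiplication by $\pi^{-1}$.

(2) The algebras $U_S$ and $\bT(\Lambda)$ have the same skew field of fractions, so the center is $U_S\cap\bT(L)$. If $m\in L$, then $N_i\mid m_i$ by \eqref{eq:compat}. In that case $u_mx^{-m}$ is a product of the central elements $h_i$. This gives the spanning set. The other assertions follow from \eqref{eq:orth}, Gordan's lemma in each orthant, and $\ell\Lambda\subset L$.
\end{proof}

\begin{prop}\label{prop:chart}
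Let $t$ be a chart at $\fm$, with vanishing set $S$. Then $U[\zeta^{-1}]=U_S[\zeta^{-1}]$ for some $\zeta\in Z_0\setminus\fm$. The point $\fm$ corresponds to a character $\theta$ of the center of $U_S$, and
$$U/\fm U=U_S/(\ker\theta)U_S .$$
Moreover, $\theta(h_i)=0$ for $i\in S$, and $\theta(u_m)=0$ for $m\in L$ with $f(m)\neq0$.
\end{prop}

\begin{proof}
The element $\pi$ is a homogeneous unit of $\tZ_\fn$, so it divides some $\zeta\in Z_0\setminus\fn$ in $\tZ$. By Lemma~\ref{lem:model}, $\tU[\zeta^{-1}]=\tU_S[\zeta^{-1}]$. Take the parts of degree zero. In particular $Z[\zeta^{-1}]$ is finitely generated, so $Z/\fm=\kk$. This gives $\theta$ and the equality of the quotients.

Let $i\in S$. The product $(x_i')^\ell x_i^\ell$ equals $h_i^{\ell/N_i}$ times a unit of $\tZ_\fn$. If $f(m)\neq0$, then $u_m^\ell$ is divisible in $\tZ_\fn$ by $x_i^\ell$ or $(x_i')^\ell$ for some $i\in S$. So powers of $h_i$ and of $u_m$ lie in the degree zero part of $\fM$, on which $\theta$ vanishes.
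\end{proof}

\begin{cor}\label{cor:finite}
If every point is isolated, then $Z$ is finitely generated, and $U$ is a finite $Z$-module of PI-degree $\deg\Lambda$. Under (H1) we also have $\tA=\tU$.
\end{cor}

\begin{proof}
Finitely many of the elements $\zeta$ generate the unit ideal of $Z$. So the first claim follows from Lemma~\ref{lem:model}(2).

Assume (H1). On a simple $\tA$-module, each central element $x^\ell$ is zero or bijective. By Lemma~\ref{lem:rec} and the proof of Proposition~\ref{prop:C}, some element $\pi$ attached to an isolated set acts bijectively. Hence these central elements generate the unit ideal of $\tA$, and so do any powers of them. For $w\in\tU$ and each $\pi$, Lemma~\ref{lem:model}(1) gives $\pi^aw\in\tA$ for large $a$. Thus $w\in\tA$.
\end{proof}

\section{Irreducible representations and the Azumaya locus}
Throughout this section $\fm$ is an isolated point. We fix a chart at $\fm$ and use the lattices \eqref{eq:lattices}. Pairing with the vectors $b_i\in\Lambda_S$ shows that
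\begin{equation}\label{eq:incl}
K_0\subset K\subset M\cap\bigoplus_{i\in S}N_i\bZ .
\end{equation}

\subsection{Weights}
The algebra $U_S$ is graded by $M$. Its part of degree $f(m)$ is $u_m\bT(\Lambda_S)=\bT(\Lambda_S)u_m$. Let $\Omega$ be the set of characters of the center $\bT(\Lambda_S\cap\Lambda^c)$ of $\bT(\Lambda_S)$ that agree with $\theta$ on $\bT(\Lambda_S\cap L)$. The lattice $\Lambda$ acts on $\Omega$ by
$$(m\cdot\gamma)(x^v)=\hq^{2\omega(v,m)}\gamma(x^v).$$

\begin{lem}\label{lem:weights}
This action makes $\Omega$ a torsor under $M/K$. With $D=\deg\Lambda$, we have
\begin{equation}\label{eq:D}
D=\deg\Lambda_S\cdot[M:K]\cdot[K:K_0]^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
The pairing $\hq^{2\omega}$ is perfect on the finite group $G=\Lambda/L$. Let $P$ be the image of $\Lambda_S$ in $G$. Then $P^\perp=\Lambda^c/L$. The set $\Omega$ is a torsor under the dual of $P\cap P^\perp$. By perfectness this dual is $G/(P+P^\perp)=M/K$.

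It follows that $|P\cap P^\perp|=[M:K]$. Hence $|P|=(\deg\Lambda_S)^2[M:K]$. Also $P^\perp/(P\cap P^\perp)\cong K/K_0$, so $|P^\perp|=[K:K_0][M:K]$. Now use $D^2=|P||P^\perp|$.
\end{proof}

Choose $\gamma_0\in\Omega$. Since $\gamma_0(h_i)=0$, equation \eqref{eq:h} gives $c\in\bZ^S$ with
$$\gamma_0(y_i)=-q_i^{2c_i+1}\qquad(i\in S).$$
This is the vector used in \eqref{eq:chamber}. For $p=c+f(m)\in c+M$, let $W_p$ be the simple $\bT(\Lambda_S)$-module with central character $m\cdot\gamma_0$. It has dimension $\deg\Lambda_S$, and $y_i$ acts on it by $-q_i^{2p_i+1}$. By Lemma~\ref{lem:weights}, $W_p\cong W_{p'}$ if and only if $p-p'\in K$.

\subsection{The classification}

\begin{thm}\label{thm:main}
For each chamber $\Delta$ there is a simple $U$-module $V_\Delta$, annihilated by $\fm$, whose restriction to $\bT(\Lambda_S)$ is $\bigoplus_{p\in\Delta}W_p$. In particular,
$$\dim V_\Delta=|\Delta|\cdot\deg\Lambda_S .$$
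Every simple module annihilated by $\fm$ is of this form, and $V_\Delta\cong V_{\Delta'}$ if and only if $\Delta'$ is a translate of $\Delta$ by an element of $K$. The point $\fm$ is Azumaya if and only if $K=K_0$ and there is one chamber modulo $K$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:chart}, we must classify the simple modules of $\overline U=U_S/(\ker\theta)U_S$. This algebra is finite dimensional. It is $M$-graded, because $\theta$ kills the central elements of nonzero degree.

\medskip\noindent\textbf{Step 1: graded simple modules.}
For $p\in c+M$ consider the induced module
$$I_p=U_S\otimes_{\bT(\Lambda_S)}W_p .$$
We place $u_m\otimes W_p$ in degree $p+f(m)$. This component is isomorphic to $W_{p+f(m)}$, so all components are simple over $\bT(\Lambda_S)$.

A graded submodule of $I_p$ is proper exactly when it vanishes in degree $p$. Hence $I_p$ has a unique graded simple quotient $V_p$. The component of degree $p+f(m)$ survives in $V_p$ if and only if $u_{-m}u_m$ acts nontrivially on $W_p$.

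We have $x^{-m}y_ix^m=q_i^{2m_i}y_i$. Therefore $u_{-m}u_m$ is the product over $i\in S$ of the factors
$$\prod_{j=1}^{m_i}(1+q_i^{2j-1}y_i)\quad\text{if }m_i\geq0,\qquad
\prod_{j=m_i+1}^{0}(1+q_i^{2j-1}y_i)\quad\text{if }m_i<0 .$$
On $W_p$ the $i$-th factor acts by $\prod_j(1-q_i^{2j})$, where $j$ runs over the integers with
$$\min(p_i,p_i+m_i)<j\le\max(p_i,p_i+m_i).$$
This scalar is nonzero exactly when $\lfloor p_i/N_i\rfloor=\lfloor(p_i+m_i)/N_i\rfloor$. Thus the support of $V_p$ is the chamber $\Delta$ containing $p$. For $p'\in\Delta$, the module $V_p$ is also a graded simple quotient of $I_{p'}$. So $V_p$ depends only on $\Delta$, and we denote it by $V_\Delta$.

\medskip\noindent\textbf{Step 2: simplicity and isomorphisms.}
By \eqref{eq:incl}, distinct points of $\Delta$ never differ by an element of $K$. So the components of $V_\Delta$ are pairwise non-isomorphic over $\bT(\Lambda_S)$. Every submodule is therefore graded, and $V_\Delta$ is simple.

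For the same reason, $u_m$ acts by zero if $m\in L$ and $f(m)\neq0$. The central elements of degree zero act by $\theta$. Thus $V_\Delta$ is a $\overline U$-module.

Translating $p$ by $K$ does not change $W_p$, so it does not change $V_p$. Conversely, if $V_\Delta\cong V_{\Delta'}$, then $W_p\cong W_{p'}$ for some $p\in\Delta$ and $p'\in\Delta'$. Then $p'-p\in K$ and $\Delta'=\Delta+(p'-p)$.

\medskip\noindent\textbf{Step 3: exhaustion.}
Take a graded composition series of the regular $\overline U$-module. A nonzero homogeneous component of a composition factor contains a simple $\bT(\Lambda_S)$-submodule. Its central character lies in $\Omega$, so it is some $W_p$. The factor is then a graded simple quotient of a shift of $I_p$, and hence is some $V_\Delta$. By Step 2 the series is also an ungraded composition series. Every simple $\overline U$-module occurs in it.

\medskip\noindent\textbf{Step 4: the Azumaya condition.}
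Summing over the chambers modulo $K$ and using \eqref{eq:D}, we obtain
$$\sum\dim V_\Delta=[M:K]\deg\Lambda_S=D\,[K:K_0]^{-1/2}.$$
By \cite[Theorem III.1.6]{BG}, applied to $U[\zeta^{-1}]$, the point is Azumaya if and only if some $V_\Delta$ has dimension $D$. This gives the last assertion.
\end{proof}

Under (H1) or (H2), Theorem~\ref{thm:1} now follows from Proposition~\ref{prop:C} and Corollaries~\ref{cor:H2} and~\ref{cor:finite}. The case (H3) is completed by Proposition~\ref{prop:cover}.

\subsection{The case of type $A$}

\begin{thm}\label{thm:A}
Let $\Lambda=\bZ^I$, and put $K_1=\bigoplus_{i\in S}N_i\bZ$. There are $[K_1:K]$ simple modules over $\fm$, each of dimension $\deg(\bZ^{I\setminus S})\prod_{i\in S}N_i$. The point $\fm$ is Azumaya if and only if $K_0=K_1$. In characteristic zero, this holds if and only if $\Spec Z$ is smooth at $\fm$.
\end{thm}

\begin{proof}
Here $M=\bZ^S$. The chambers are the translates by $K_1$ of a box with $\prod N_i$ points. So the first two assertions follow from Theorem~\ref{thm:main}.

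For the last one, let $C=\bT(\Lambda_S\cap L)$ and
$$R=C[v_i,w_i\mid i\in S]/(v_iw_i-h_i).$$
Grade $R$ by $K_1$, with $\deg v_i=N_i\ep_i=-\deg w_i$. Choose a splitting $L\cong(\Lambda_S\cap L)\oplus K_0$. Lemma~\ref{lem:model}(2) then identifies the center of $U_S$ with $\bigoplus_{a\in K_0}R_a=R^\Gamma$, where $\Gamma=\Hom(K_1/K_0,\kk^\times)$.

The point $\fm$ is the image of a $\Gamma$-fixed point with all $v_i=w_i=0$. In characteristic zero the differentials of the $h_i$ are independent, so $\Spec R$ is smooth there. The group $\Gamma$ scales $v_i$ and $w_i$ by inverse characters. It therefore acts on the tangent space faithfully and without reflections. By the Chevalley--Shephard--Todd theorem, the quotient is smooth at $\fm$ exactly when $\Gamma$ is trivial.
\end{proof}

\begin{rem}
If $\ell$ is coprime to all $d_i$, then $K_0\supset\ell\bZ^S=K_1$. So every isolated point is Azumaya, in any characteristic. This agrees with \cite{MNTY}.
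\end{rem}

\begin{ex}
Let $I=\{1,2\}$, with $1$ mutable, $b_1=2\ep_2$ and $\omega(\ep_2,\ep_1)=1$. Then $d_1=2$ and $D=\ell$. Suppose that $\ell$ is even, so that $N_1=\ell/2$. At the point where $x_1$ and $x_1'$ vanish we have $K=\ell\bZ$. There are two irreducible representations over it, each of dimension $\ell/2$, although the classical variety is smooth.
\end{ex}

\section{On quantum higher Teichm\"uller theory}
In this section we verify that all points are isolated under (H3). We then express the chambers in terms of local systems. The ground field is $\bC$ unless stated otherwise.

\subsection{The Fock--Goncharov seed}
Let $\Sigma$ be a connected compact oriented triangulable surface with at least two marked points. All marked points lie on the boundary, and every boundary circle contains one.

A \textbf{decorated flag} $\sa$ in $\bC^n$ is a flag with a volume form $\sa_i\in\bigwedge^i\bC^n$ on each of its subspaces. We put $\sa_0=1$, and $\sa_n$ is the standard volume form. Consider a triangle with decorated flags $\sa,\sbb,\scc$ at its corners. It carries the quiver of the $n$-triangulation, with half arrows along its sides. The vertex $(i,j,k)$, where $i+j+k=n$, has the \textbf{label}
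$$(\sa_i\sbb_j\scc_k)=\sa_i\wedge\sbb_j\wedge\scc_k\in\bC .$$
Gluing these quivers along a triangulation of $\Sigma$ gives the Fock--Goncharov seed. Its variables are the labels up to sign, and the boundary vertices are frozen \cite{FG06}.

By the theorem of Ishibashi, Oya and Shen \cite{IOS}, $\Ucl$ is the ring of functions on the moduli space of decorated twisted $\SL(n)$-local systems whose flags at the two ends of each boundary interval are opposite. We identify $Y$ with this space. It is the quotient of an affine open subset of a product of copies of $\SL(n)$ and of the decorated flag variety by a free action of $\SL(n)$. The flags on one boundary interval provide a global slice.

We take for $\omega$ the L\^e--Yu matrix $\overline{\mathsf P}_\lambda$, so that $\bT$ is the reduced $A$-torus of \cite{LY,KW25}. It satisfies \eqref{eq:compat} with $d_i=2n^2$; see \cite{HW}, or \cite[Lemmas 4.1 and 4.3]{KW25}. Thus $q_i=q=\hq^{2n^2}$, and $N$ is the integer called $m$ in \cite{KW25}.

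\subsection{Cutting the surface}
We call the triangles above \textbf{big}. We also need the elementary triangles of \cite{GS,SW}. A \textbf{thin triangle} of level $i$ has an apex $\sa$ and a base with ends $\sbb,\sbb'$, whose flags differ exactly in dimension $i$. It has two sides, $\sa\sbb$ and $\sa\sbb'$, and the base does not count as a side. The sides carry vertices labeled $(\sa_{n-j}\sbb_j)$ and $(\sa_{n-j}\sbb'_j)$, which are identified for $j\neq i$. The quiver is that of one crossing of level $i$ in a double wiring diagram.

A strip of thin triangles is thus the double wiring diagram of a word, not necessarily reduced. The sign of a letter records the side of the strip on which the base lies. The quiver on the bounded regions is that of a plabic fence. It is sink-recurrent by \cite[Theorem 5.6]{GLSS}; see also \cite[Proposition 7.9]{GL}. Hence it lies in $\cC$.

We use two standard moves on wiring diagrams \cite{BFZ,GS,SW}.

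\medskip\noindent\textbf{Braid moves.}
Suppose that $\sa$ and $\sbb$ are opposite. They determine a basis up to scaling. Delete the vertices on $\sa\sbb$ from the big triangle $\sa\sbb\scc$. What remains is a strip of thin triangles with apex $\scc$. Its bases form a gallery of coordinate flags from $\sa$ to $\sbb$, along a reduced word of the longest permutation. A braid move on this word is a mutation.

\medskip\noindent\textbf{Slides.}
Glue a big triangle $\sa\sbb'\scc$ to a thin triangle of level $i$ with apex $\sa$ and base $\sbb\sbb'$. Mutate successively at the vertices $(\sa_j\sbb'_i\scc_k)$ for $j=n-i,\dots,1$. The result is the big triangle $\sa\sbb\scc$, glued to a thin triangle with apex $\scc$ and base $\sbb\sbb'$. Indeed, the rows of the big triangle parallel to $\sa\scc$ form a wiring diagram, and we move one crossing of the opposite sign through it. Passing a crossing of the same level is a mutation. Passing any other crossing leaves the quiver unchanged.

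\medskip
In both moves, the old and new labels satisfy a three-term Pl\"ucker relation. Up to invertible factors, the other two terms are the products of the labels of the incoming and of the outgoing neighbors. For a slide the relation is
\begin{multline*}
(\sa_j\sbb'_i\scc_k)(\sa_{j-1}\sbb_i\scc_{k+1})\\
=u\,(\sa_j\sbb_i\scc_k)(\sa_{j-1}\sbb'_i\scc_{k+1})
+u'\,(\sa_j\sbb_{i-1}\scc_{k+1})(\sa_{j-1}\sbb_{i+1}\scc_k),
\end{multline*}
where $u,u'$ are nonzero and depend only on $\sbb,\sbb'$.

\begin{prop}\label{prop:cover}
For every closed point $\xi\in Y$ there are a seed and a set $J$ of mutable vertices such that $B|_J\in\cC$ and no variable outside $J$ vanishes at $\xi$. Consequently, all points are isolated under (H3).
\end{prop}

\begin{proof}
A \textbf{model} consists of a seed $t$, a set $F\subset I$ containing the frozen vertices, and an oriented surface glued from big and thin triangles along sides. The unglued sides are called \textbf{leaves}. Let $Y_F\subset Y$ be the open set where the variables in $F$ are nonzero. We require $\xi\in Y_F$ and the following conditions.
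\begin{enumerate}
\item[(a)] The glued quiver, with the vertices on leaves deleted, is the quiver of $t$ on $I\setminus F$.
\item[(b)] The triangles carry decorated flags, depending regularly on the point of $Y_F$ and compatible along glued sides. The labels on leaves are units of $\cO(Y_F)$. Every other label is a unit times the corresponding cluster variable.
\item[(c)] All corners lie on the boundary, and every boundary circle contains a leaf.
\end{enumerate}
A triangulation of $\Sigma$ gives a model. We will remove its big triangles one at a time.

\medskip\noindent\textbf{Step 1: the moves preserve (a) and (b).}
Two sides of a big triangle cannot be joined directly or by a strip of thin triangles. Otherwise, by orientability, their common corner would be interior or would lie on a boundary circle without a leaf. So the vertices outside $F$ that take part in a move are distinct in $t$. The mutated vertex $v$ is interior to the triangles involved. Thus the move agrees with $\mu_v$ on $I\setminus F$, and (a) is preserved.

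For (b), assume first that $v$ has a neighbor outside $F$. The ring $\cO(Y_F)$ lies in the Laurent rings of $t$ and of $\mu_wt$ for all $w\notin F$. Its units are therefore scalar multiples of Laurent monomials in the variables of $F$.

Let $\delta\in\cO(Y_F)$ be the new label. Let $R_1$ and $R_2$ be the products of the variables at the incoming and at the outgoing neighbors of $v$ outside $F$. The Pl\"ucker relation and the exchange relation read
$$X_v\delta=u_1R_1+u_2R_2,\qquad X_vX_v'=u_1'R_1+u_2'R_2,$$
with units $u_1,u_2,u_1',u_2'$. Since $\delta$ is a Laurent polynomial in $\mu_vt$, the second binomial divides the first. Their Newton polytopes are segments with the same projection to the coordinates outside $F$. That projection is not a point, because $R_1\neq R_2$. Hence the quotient is a monomial in the variables of $F$, and $\delta$ is a unit times $X_v'$.

It remains to see when $v$ can have no neighbor outside $F$. In a slide with $n\geq3$, one neighbor is an interior vertex of the big triangle or a vertex just mutated. In a braid move with $n\geq4$, the quiver on the bounded regions is connected and has at least three vertices. So the only exceptions are a slide with $n=2$ and a braid move with $n=3$, when all labels on the outer sides of the triangles involved are units. In these cases we cut along the outer sides instead of making the move. This preserves (a)--(c). It splits off a component with a single vertex outside $F$, and we set that component aside.

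\medskip\noindent\textbf{Step 2: removing a big triangle.}
Suppose that a component not set aside contains a big triangle. By (c), some big triangle is joined to a leaf by a strip of thin triangles, possibly empty. Slide these thin triangles through the big triangle one by one. Slides do not change the boundary. We obtain a big triangle $\sa\sbb\scc$ whose side $\sa\sbb$ is a leaf.

By (b), the flags $\sa$ and $\sbb$ are opposite on all of $Y_F$. They determine a regular basis, which we normalize by the decoration of $\sa$. Replace the big triangle by the strip with apex $\scc$ described above.

The Weyl group translates of the big cell cover the flag variety. So at the point $\xi$, the flag $\scc$ is opposite to some coordinate flag. Use braid moves to reach a gallery that passes through this coordinate flag. The labels on the side joining it to $\scc$ are nonzero at $\xi$. Add the vertices of that side to $F$, and cut along it if it is not already a leaf. Every boundary circle affected by this step contains a copy of that side, so (c) holds again. The new model has one big triangle fewer.

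\medskip\noindent\textbf{Step 3: conclusion.}
After finitely many steps, every component is a strip or has a single vertex outside $F$. By (a), the quiver on $J=I\setminus F$ is a disjoint union of quivers in $\cC$. This proves the first assertion. The open sets $Y_F$ cover $Y$, so the second follows from Corollary~\ref{cor:H2}.
\end{proof}

\begin{cor}\label{cor:skein}
Theorems~\ref{thm:1} and~\ref{thm:2} hold for the reduced stated $\SL(n)$-skein algebra of a polygon, for every $n$, every root of unity and every algebraically closed field.
\end{cor}

\begin{proof}
Over $\bZ[\hq^{\pm1}]$, the $A$-quantum trace identifies this skein algebra with the quantum cluster algebra \cite{CHW}. For a polygon the trace is injective over every ground domain \cite{LY}. So the skein algebra over $\kk$ is $\tA$. For a fan triangulation, the mutable quiver is that of a strip of thin triangles. Hence (H1) holds, and $\tA=\tU$ by Corollary~\ref{cor:finite}.
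\end{proof}

\subsection{Framed local systems and the Steinberg character}
A torus acts on $Y$ by rescaling the decorations, and the cluster variables are eigenfunctions. Let $\Lambda$ be the lattice of invariant monomials. It contains the $b_i$, and the action factors through the torus $H=\Hom(\bZ^I/\Lambda,\bC^\times)$. The $H$-orbits in $Y$ are the isomorphism classes of \textbf{framed} local systems, that is, local systems with undecorated flags at the marked points.

The shadows of Section~\ref{sec:Frob} are exactly the points with closed $H$-orbit. Indeed, the ideals $\fM$ cut out the closed orbits in $\Spec\tZ$. The finite surjections $\Spec\tZ\to\Spec\Ucl_0\leftarrow Y$ match closed orbits with closed orbits.

An endomorphism of a framed local system $\xi$ preserves two opposite flags, so it is diagonal. The endomorphism algebra is therefore $\bC^r$ for some $r$. Its idempotents split $\xi$ into indecomposable summands, of ranks $n_1,\dots,n_r$. We use the notation \eqref{eq:St}.

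\begin{thm}\label{thm:St}
Let $\xi$ be a shadow of $\fm$. In a chart at $\fm$ we have $K\subset NM$. Put $\nu=[NM:K]$ and $\mu=[K:K_0]^{1/2}$. There is a coset $\Xi\in Q/NQ$ such that the simple modules over $\fm$ map $\nu$-to-one onto $\{\lambda\in\Xi\mid\mathrm{mult}(\lambda)\neq0\}$. Those attached to $\lambda$ have dimension
$$\frac{D}{\mu\nu N^{e-r+1}}\,\mathrm{mult}(\lambda).$$
If $\Sigma$ is a polygon, or if $\ell$ is coprime to $2n$, then $\mu=\nu=1$.
\end{thm}

\begin{proof}
We compute the stabilizer $H_\xi$ and its action on the tangent space $T_\xi Y$ in two ways.

\medskip\noindent\textbf{Geometric computation.}
A rescaling of the decorations fixes $\xi$ exactly when it is induced by an automorphism of the framed local system with determinant one. The rescalings that act trivially on $Y$ come from the center of $\SL(n)$, because three generic flags have no other automorphisms. Hence $H_\xi=(\bC^\times)^r/\bC^\times$, and its character group is $Q$.

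Let $\fg=\mathfrak{sl}_n$. Let $\mathfrak u_p$ be the nilradical of the stabilizer of the flag at the marked point $p$. As a virtual representation of $H_\xi$,
$$T_\xi Y=\sum_p\fg/\mathfrak u_p-\chi(\Sigma)\,\fg .$$
If $p,p'$ are the ends of a boundary interval, their flags are opposite. So $\fg/\mathfrak u_p+\fg/\mathfrak u_{p'}$ equals $\fg$ up to trivial summands. Sum this over all boundary intervals. The number of marked points is $\tau+2\chi(\Sigma)$, so $T_\xi Y=(\tau/2)\fg$ up to trivial summands. Thus the nontrivial weights are the characters $(t_a/t_b)^{\pm1}$, each with multiplicity $e_{ab}$.

\medskip\noindent\textbf{Computation in the chart.}
By \eqref{eq:shadow}, we have $X_i(\xi)=X_i'(\xi)=0$ for $i\in S$, and the other variables of the seed are nonzero at $\xi$. By Lemma~\ref{lem:model} with $\hq=1$, a neighborhood of $\xi$ is given by the equations
$$X_iX_i'=(1+X^{b_i})X^{[-b_i]_+}\qquad(i\in S).$$
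Hence the character group of $H_\xi$ is $\bZ^S/M$. The nontrivial tangent weights are the nonzero elements among $\pm\bar\ep_i$ $(i\in S)$, where $\bar\ep_i$ is the class of $\ep_i$.

\medskip\noindent\textbf{Comparison.}
We obtain $\bZ^S/M\cong Q$. If $s_0$ denotes the number of $i\in S$ with $\bar\ep_i=0$, then $|S|=e+s_0$ and $\rank M=e+s_0-r+1$. Moreover, for some $\lambda_0\in Q$,
\begin{equation}\label{eq:char}
\prod_{i\in S}\bigl(1+t^{\bar\ep_i}+\dots+t^{(N-1)\bar\ep_i}\bigr)=N^{s_0}\,t^{\lambda_0}\,\mathrm{St}_\xi .
\end{equation}

The set $\Delta_z-Nz$ consists of the points of $\{0,\dots,N-1\}^S$ that are congruent to $c-Nz$ modulo $M$. By \eqref{eq:char},
$$|\Delta_z|=N^{s_0}\,\mathrm{mult}(\lambda),\qquad\text{where }\lambda=\bar c-N\bar z-\lambda_0 .$$
As $z$ varies, $\lambda$ runs through a coset $\Xi$ of $NQ$. Since $Q$ is torsion free, $M\cap N\bZ^S=NM$. So $K\subset NM$ by \eqref{eq:incl}, and the chambers with a given $\lambda$ form one orbit of $NM$. They give $\nu$ classes modulo $K$.

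By \eqref{eq:D}, $\mu$ is rational, hence an integer, and $\deg\Lambda_S=D/(\mu\nu N^{\rank M})$. Theorem~\ref{thm:main} now gives the dimensions.

If $\ell$ is coprime to $2n$, then $N=\ell$, so $N\Lambda\subset L$. If $\Sigma$ is a polygon, the monomials $X^{b_i}$ are birational coordinates on the space of configurations of flags \cite{FG06}. Then $\Lambda=\sum\bZ b_i$, and again $N\Lambda\subset L$ by \eqref{eq:compat}. In both cases $NM\subset K_0\subset K\subset NM$.
\end{proof}

\begin{ex}\label{ex:St}
Let $\Sigma$ be a $2s$-gon, and let the flags of $\xi$ alternate between two opposite flags. The stabilizer has maximal dimension, so the orbit is closed and $\xi$ is a shadow. Here $r=n$ and $\tau=2s-2$. Up to a monomial, $\mathrm{St}_\xi$ is the character of $\mathrm{St}^{\otimes(s-1)}$, where $\mathrm{St}$ is the simple $\mathfrak{sl}_n$-module of highest weight $(N-1)\rho$.

Only finitely many configurations of flags are fixed by a maximal torus. So the locus $X_i=X_i'=0$ $(i\in S)$ in the chart has finitely many $H$-orbits, and $\rank\Lambda_S=|S|$. The vectors $b_i$ $(i\in S)$ then span $\Lambda_S$ rationally. Hence $\omega$ vanishes on $\Lambda_S$, and $\deg\Lambda_S=1$. The same finiteness shows that $s_0=0$.

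Therefore, at every root of unity, the irreducible representations over $\fm$ correspond to the weights of $\mathrm{St}^{\otimes(s-1)}$ in one coset of $N$ times the root lattice. Their dimensions are the weight multiplicities. For $n=2$ and $s=3$, there is either one representation of dimension $N$, or there are two, of dimensions $a$ and $N-a$.
\end{ex}

\end{document}
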